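\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{stmt}[thm]{Statement}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\Quant}{Quant}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ms}{SS}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Quantization of Rectifiable Lagrangians]{Quantization of Rectifiable Lagrangians and Autoequivalences of the Weyl Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

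\begin{abstract}
The main theorem of Dodd's paper on $p$-cycles asserts the existence, classification and rigidity of holonomic $\D$-modules attached to certain Lagrangians $L$ with $H^1_{dR}(L)=0$. It cannot be proved as stated, because it is false. Kanel-Belov and Fedorov have disproved the first assertion, and we disprove the other two, with $L\cong\A^2$. We then give a short proof of all three when a polynomial symplectomorphism carries $L$ to a conormal bundle. This recovers Dodd's main application in full: the Morita autoequivalences of the $n$-th Weyl algebra form a group isomorphic to $\mathrm{Symp}(T^*\A^n)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To quantize a Lagrangian $L$ in a cotangent bundle is to find an object on the base whose support, in a suitable sense, is $L$. For real manifolds one can use sheaves and their microsupports \cite{KS,Ta}. For a smooth complex variety $X$, Kontsevich \cite{Ko} proposed to use holonomic $\D_X$-modules and their reductions mod $p$. In this paper we use the first theory to construct objects of the second.

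Over a field $k$ of characteristic $p$, the ring $\D_{X_k}$ is an Azumaya algebra of rank $p^{2\dim X}$ on the Frobenius twist $T^*X_k^{(1)}$ \cite{BMR}. A coherent module therefore has a support there, its \emph{$p$-support}. Its generic length along a component is a multiple of $p^{\dim X}$, and the quotient is called the \emph{multiplicity}.

\begin{defn}\label{def:quant}
Let $L\subset T^*X$ be a closed irreducible Lagrangian. We write $\Quant(L)$ for the set of isomorphism classes of holonomic modules $M$ with \emph{constant arithmetic support $L$, of multiplicity one}. This means that $M$ and $L$ have models over a finitely generated ring $R\subset\C$ such that $M_k$ has $p$-support $L_k^{(1)}$, with multiplicity one, for every map from $R$ to an algebraically closed field $k$ of positive characteristic.
\end{defn}

Kontsevich conjectured that, for smooth $L$ with $H_1(L,\mathbb Z)=0$, this set has one element, which has no self-extensions \cite[Conjecture 5]{Ko}. Dodd's main theorem is the following version.

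\begin{stmt}[{\cite[Theorem 1.7]{Do}}]\label{stmt}
Let $X$ be smooth and affine, and let $L\subset T^*X$ be a smooth irreducible Lagrangian with $H^1_{dR}(L)=0$. Suppose that $L$ is unobstructed. Then:
\begin{enumerate}
\item[(a)] $\Quant(L)$ contains an irreducible module;
\item[(b)] $\Quant(L)$ is a torsor over the finite group of finite order characters of $\pi_1(L)$;
\item[(c)] $\Ext^1(M,M)=0$ for every $M\in\Quant(L)$.
\end{enumerate}
\end{stmt}

Here ``unobstructed'' means that a certain $\mathbb Q/\mathbb Z$-divisor on $L$ is the local monodromy of a finite order character on an open subset. This is automatic when $\mathrm{Pic}(L)=0$, since $\sum a_i\,\mathrm{div}(h_i)$ is realized by $\prod h_i^{a_i}$ (cf.\ \cite[Corollary 1.9]{Do}).

There is no proof of Statement \ref{stmt} at full strength. Kanel-Belov and Fedorov \cite{KF} recently gave counterexamples to (a), and asked which conditions on the embedding of $L$ would restore it. Our first result, which is independent of theirs, shows that (b) and (c) can fail even when (a) holds.

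\begin{thm}\label{thm:counter}
Let $X$ be the complement of a smooth conic in $\PP^2$. There is a closed Lagrangian $L\cong\A^2$ in $T^*X$ such that $\Quant(L)$ contains infinitely many irreducible modules $M$, each with $\Ext^1(M,M)\neq0$.
\end{thm}

So a further hypothesis is needed, and we use the following one.

\begin{defn}
Given a closed embedding $X\subset\A^n$, let $\tilde L\subset T^*\A^n$ be the inverse image of $L$ under $T^*\A^n|_X\to T^*X$. We call $L$ \emph{rectifiable} if, for some embedding, $\tilde L=\phi(T^*_Z\A^n)$, where $\phi$ is a polynomial symplectomorphism and $Z\subset\A^n$ is smooth, closed and connected.
\end{defn}

The graph of a symplectomorphism of $T^*\A^n$ is rectifiable, and so is the graph of an exact one-form on $X$. By \cite{AM}, so is every smooth irreducible $L\subset T^*\A^1$ with $H^1_{dR}(L)=0$. Our main theorem is:

\begin{thm}\label{thm:main}
If $L$ is rectifiable and $H^1_{dR}(L)=0$, then (a), (b) and (c) hold.
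\end{thm}

No monodromy condition is required. We also obtain the application stated as \cite[Theorem 1.10]{Do}, which was conjectured by Belov-Kanel and Kontsevich \cite{BK}. Let $A=\D(\A^n)$, and let $\mathrm{MAut}(A)$ be the group of isomorphism classes of invertible $\C$-central $A$-bimodules.

\begin{thm}\label{thm:weyl}
There is a group isomorphism $\mathrm{Symp}(T^*\A^n)\to\mathrm{MAut}(A)$, $\phi\mapsto M_\phi$, where $M_\phi$ has constant arithmetic support equal to the graph of $\phi$.
\end{thm}

Dodd deduces this from Statement \ref{stmt}, so it needs a new proof. The preprint \cite{KEY} addresses, by other methods, the corresponding conjecture for automorphisms of $A$. We make no claim about that conjecture. No result of \cite{Do}, \cite{KF} or \cite{KEY} is used below.

\subsection{Key ideas of the paper}

The argument of \cite{Do} starts in characteristic $p$ and lifts, using deformation theory on a compactification, Witt vectors and $p^m$-curvature. We construct $M_\phi$ directly over $\C$, so nothing has to be lifted. There are three steps.

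First, $\phi$ is isotopic to the identity. Moving sheaves along the isotopy and applying the Riemann--Hilbert correspondence gives a \emph{regular} holonomic module $F$ with one extra variable $t$. The bimodule will be $F/(\partial_t-1)F$. Second, convolving $F$ with its dual shows that its $p$-support is a family of graphs, indexed by the value of $\partial_t^p$. Third, regularity forces the Liouville form to have logarithmic poles on these graphs. Affine space has no nonzero logarithmic one-forms, so the family is constant, and it can be read off from the characteristic variety.

Several ideas are borrowed. The use of the extra variable and the argument of Lemma \ref{lem:sep} are adapted from Tamarkin \cite{Ta}. The transport of sheaves is due to Guillermou, Kashiwara and Schapira \cite{GKS}. Our approximations are modelled on Guillermou's doubled sheaves \cite{Gu} and on the limits in \cite{GV}. Perverse sheaves were attached to exact holomorphic Lagrangians, through Floer theory, by Jin \cite{Ji}. The role of logarithmic poles comes from Kontsevich \cite{Ko} and Bitoun \cite{Bi}. The generic linear change of coordinates goes back to Bernstein (see \cite{Et}), and the twist in Lemma \ref{lem:log} is a form of Katz's middle convolution.

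\subsection{Notations and Conventions}

We use the standard theory of holonomic modules as in \cite{HTT}, and write $\Ch$ for the characteristic variety. The conditions in Definition \ref{def:quant} are constructible on each $\Spec(R/p)$, so we may and do take $k=\overline{\mathbb F}_p$. The phrase ``for all $k$'' means for all $R\to k$, once $R$ is large enough. In particular, $p$ exceeds any fixed bound. We need three facts about a nonzero holonomic module $M$ on a smooth affine variety.

\begin{enumerate}
\item[(P1)] For all $k$, the $p$-support of $M_k$ is nonempty and Lagrangian. On affine space, the degrees of its components are bounded independently of $k$. These are results (a), (b), (d) of the introduction to \cite{Bi}.

\item[(P2)] For all $k$, if a function $h$ vanishes on the $p$-support of $M_k$, then its leading term in the cotangent variables vanishes on $\Ch(M)_k^{(1)}$. Indeed, a power of $h$ kills $M_k$, and we take symbols for a good filtration whose associated graded is $R$-free.

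\item[(P3)] Direct image under a closed embedding $i:X\to X'$ pulls back the $p$-support along $T^*X'|_X\to T^*X$ and preserves multiplicities. In local coordinates, $i_*$ is the external product with a delta module, for which this is clear.
\end{enumerate}

Multiplicities add in exact sequences. So (P1) shows that \emph{every member of $\Quant(L)$ is irreducible}.

\section{A Lagrangian Plane with Many Quantizations}

In this section we prove Theorem \ref{thm:counter}. The modules are the classical Whittaker systems on a homogeneous space of $PGL_2$.

Let $Q=\PP^1\times\PP^1\setminus\text{diagonal}$, with coordinates $t_1,t_2$. The swap acts freely on $Q$, and the quotient is $X$. Put
\[
g=t_1-t_2,\qquad v=\partial_1+\partial_2,\qquad C=g^2\partial_1\partial_2 .
\]
In the chart $u=1/t_1$ we have $v=\partial_2-u^2\partial_u$ and $C=-(1-ut_2)^2\partial_u\partial_2$, where $1-ut_2$ is a unit. Thus $v$ and $C$ are regular on $Q$. They commute, and they descend to $X$.

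Define $L\subset T^*X$ by the equations $\sigma(v)=1$, $\sigma(C)=0$ on the symbols. The formulas show that the inverse image of $L$ in $T^*Q$ is the disjoint union of the graphs of $dt_i$ over $\{t_i\ne\infty\}$, for $i=1,2$. The swap exchanges these graphs. Hence $L$ is a smooth closed Lagrangian, of generic degree two over $X$, and $(t_1,1/g)$ identifies it with $\A^2$.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
For rational $\nu\in(0,\frac12)$, set $\kappa=\nu(1-\nu)$ and
\[
M_\nu=\D_X/\bigl(\D_X(v-1)+\D_X(C-\kappa)\bigr).
\]
On $T^*Q$, the two symbols vanish together only on the zero section and on the conormal bundles of $\{t_i=\infty\}$. So $M_\nu$ is holonomic. Its solutions are the functions $e^{(t_1+t_2)/2}b(g)$ with
\begin{equation}\label{eq:bessel}
b''=\Bigl(\frac14+\frac{\nu(\nu-1)}{g^2}\Bigr)b .
\end{equation}
Thus $M_\nu$ has generic rank two. Its monodromy around $g=0$ has the distinct eigenvalues $e^{\pm2\pi i\nu}$, so the $M_\nu$ are pairwise non-isomorphic.

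Now reduce mod $p$. The ideal of $L_k^{(1)}$ is generated by the central elements $v^p-1=(v-1)^p$ and $C_p=g^{2p}\partial_1^p\partial_2^p$. Both $C$ and $C_p$ are invariant under $PGL_2(k)$. This group acts transitively on $Q_k$, and a stabilizer is a torus acting on the cotangent space with weights $\pm1$. So every invariant symbol is a polynomial in $\sigma(C)$. By induction on the order, $C_p=q(C)$ for a polynomial $q$.

For every integer $j$ we have $C_pg^j=0$ and $Cg^j=j(1-j)g^j$. Taking $j\equiv\nu\pmod p$ gives $q(\kappa)=0$. Hence both central elements kill $M_{\nu,k}$. This module has generic rank $2p^2$ over $X_k^{(1)}$, so its generic length on $L_k^{(1)}$ is $p^2$. Therefore $M_\nu\in\Quant(L)$, and $M_\nu$ is irreducible.

Finally, let $P=\D_X/(\D_X(v-1)+\D_X(C-\kappa)^2)$. Right multiplication by $C-\kappa$ gives an exact sequence
\[
M_\nu\to P\to M_\nu\to0 .
\]
Differentiating the solution $b=g^\nu(1+\cdots)$ of \eqref{eq:bessel} in $\nu$ gives a solution of $P$ involving $\log g$. So the monodromy of $P$ is not semisimple, and $P$ is neither $M_\nu$ nor $M_\nu^{\oplus2}$. The first arrow is therefore nonzero, hence injective, and the extension does not split.
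\end{proof}

\begin{rem}
The proofs of (a), (b) and (c) in \cite{Do} all use the last lemma of its appendix. That lemma says that the de Rham cohomology of an $R$-model, on an affine variety, is a direct sum of finitely generated $R$-modules. It fails for $R[g^{\pm1}]e^g$ on $\Gm$. The class of $g^{-1}e^g\,dg$ has residue $1$, so it is not torsion. Yet for every $m$ it is $m!$ times the class of $g^{-m-1}e^g\,dg$.
\end{rem}

\section{The Regular Module of a Lagrangian}

This section takes place over $\C$. Let $W=\A^d$, and write $(w,\zeta)$ for points of $T^*W$. Let $L$ be the image of the zero section under a polynomial symplectomorphism $\Phi$, and choose $f$ with $df=\zeta\,dw|_L$. Put $Y=W\times\A^1$, with projection $\pi:Y\to W$ and coordinates $(w,t;\xi,\tau)$ on $T^*Y$. Set
\[
\Omega=\{\tau\neq0\},\qquad
\Lambda=\{(w,-f;\tau\zeta,\tau):(w,\zeta)\in L,\ \tau\neq0\}.
\]
We denote the zero section of $T^*Y$ by $0$. Our goal is:

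\begin{thm}\label{thm:regular}
Suppose that $L\to W$ is finite, of degree $r$. Then there is an irreducible regular holonomic $\D_Y$-module $F$ with $\Ch(F)\subset\Lambda\cup0$, whose characteristic cycle contains $\overline\Lambda$ with multiplicity one.
\end{thm}

\subsection{Microsupports}

We use complexes of sheaves of $\C$-vector spaces in the classical topology, and identify complex covectors with their real parts. The microsupport $\ms$ and its estimates \cite{KS} extend to unbounded complexes; see \cite{RS} and \cite[Part 1]{Gu}. A complex is \emph{simple} along a smooth Lagrangian part of its microsupport if its microlocal stalk there has total dimension one. Besides the estimates for proper direct images and non-characteristic inverse images, we use the following.

\begin{enumerate}
\item[(S1)] \cite[Lemma 3.2]{GV} To an open conic set $\Theta\subset T^*Y\setminus0$ is attached a class of relatively compact, locally closed sets $\Sigma\subset Y$, the \emph{$\Theta$-lenses}. They satisfy $\ms(\C_\Sigma)\subset\Theta\cup0$. One has $\ms(K)\cap\Theta=\emptyset$ if and only if $\RHom(\C_\Sigma,K)=0$ for all of them.

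\item[(S2)] \cite[Corollary 6.4.5]{KS} In local coordinates, each covector in $\ms(R\mathcal Hom(G,K))$ is a limit of differences $a_i-b_i$, where $a_i\in\ms(K)$ and $b_i\in\ms(G)$ have base points tending to the given one.

\item[(S3)] \cite[Proposition 3.12]{GKS} Let $(\varphi_s)_{s\in I}$ be a homogeneous Hamiltonian isotopy of $T^*Y\setminus0$, with Hamiltonian $h_s$. For a closed conic set $S\subset T^*Y\setminus 0$, put
\[
\hat S=\{(\varphi_s(a);s,-h_s(\varphi_s(a))):a\in S,\ s\in I\}\subset T^*(Y\times I).
\]
Restriction to $Y\times\{s\}$ is an equivalence from locally bounded complexes with microsupport in $\hat S\cup0$ to those with microsupport in $\varphi_s(S)\cup0$.
\end{enumerate}

Transport from one slice to another in (S3) preserves simplicity. Indeed, simplicity propagates along a connected smooth part of $\hat S$ and is compatible with transversal restriction \cite[\S7.5]{KS}.

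\subsection{Construction of the module}

\begin{lem}\label{lem:limit}
There is a complex $K$ on $Y$, simple along $\Lambda$, with $\ms(K)\cap\Omega=\Lambda$ and $R\pi_*K=0$.
\end{lem}

\begin{proof}
Write $\Phi=\beta\Psi$, where $\beta$ is affine and $\Psi$ is tangent to the identity at the origin. The maps $z\mapsto s^{-1}\Psi(sz)$, together with a path in the affine symplectic group, give a smooth family of polynomial symplectomorphisms $\Phi_s$, $s\in\mathbb R$, with $\Phi_0=\mathrm{id}$ and $\Phi_1=\Phi$. Write $\Phi_s(w,\zeta)=(w_s,\zeta_s)$ and $\zeta_s\,dw_s=\zeta\,dw+df_s$, with $f_s$ smooth in $s$ and $f_0=0$. Then
\[
\varphi_s(w,t;\tau\zeta,\tau)=(w_s,\,t-f_s(w,\zeta);\,\tau\zeta_s,\tau)
\]
preserves the Liouville form. So it is a homogeneous Hamiltonian isotopy of $\Omega$. After adjusting constants, $\varphi_1$ carries the nonzero conormals of $\{t=0\}$ onto $\Lambda$.

Suppose that $S\subset\Omega$ is conic and compact modulo $\mathbb R_{>0}$. Take $I=(-1,2)$, and cut off the Hamiltonian outside a neighbourhood of $\bigcup_{s\in\bar I}\varphi_s(S)$. This gives an isotopy of all of $T^*Y\setminus0$, without changing $\hat S$. The categories and restriction functors in (S3) are thus independent of the cutoff, and compatible with enlarging $S$. We obtain an exact functor $T$, transport from time $0$ to time $1$, on locally bounded complexes whose microsupport lies in some such $S\cup 0$. It moves microsupports by $\varphi_1$, away from $0$.

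Choose smooth compactly supported functions $0\le g_1\le g_2\le\cdots$ on $W$, with $g_j\geq j$ on $\{|w|\le j\}$. Set
\[
G_j=\C_{\{0<|t|\le g_j(w)\}}.
\]
This is the direct image of $\ker(\C_{\{u\le g_j\}}\to\C_{\{u\le0\}})$ under the proper map
\[
W\times S^1\times\mathbb R\to Y,\qquad (w,\theta,u)\mapsto(w,ue^{i\theta}).
\]
Every nonzero covector in the microsupport of that kernel has a nonzero $du$ component. Hence $\ms(G_j)\subset\Omega\cup0$. As $G_j$ has compact support, $TG_j$ is defined. Using the restriction maps $G_{j+1}\to G_j$, put $K=\operatorname{holim}_jTG_j$.

The open sets $\Omega_j=\varphi_1(\Omega\cap\{|t|<g_j\})$ exhaust $\Omega$. On $\{|t|<g_j\}$, all the $G_i$ with $i\geq j$ equal $\C_{\{t\ne0\}}$. So on $\Omega_j$ the complex $TG_j$ is simple with microsupport $\Lambda$, and the cones of $TG_i\to TG_j$ have no microsupport. By (S1), for each $\Omega_j$-lens $\Sigma$ the tower $\RHom(\C_\Sigma,TG_i)$ is constant for $i\geq j$. Its limit is $\RHom(\C_\Sigma,K)$. By (S1) again, the cone of $K\to TG_j$ has no microsupport in $\Omega_j$.

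This proves the claims over $\Omega$. Replacing $K$ by the cone of $\pi^{-1}R\pi_*K\to K$ does not affect them, and gives $R\pi_*K=0$.
\end{proof}

\begin{lem}\label{lem:sep}
If $L\to W$ is finite, then $\ms(K)\subset\Lambda\cup0$.
\end{lem}

\begin{proof}
We work over a bounded open subset of $W$, where $|\zeta|\le a$ on $L$ for some constant $a$. Let $\Theta=\{|\xi|>(a+1)|\tau|\}$, and let $\Sigma$ be a $\Theta$-lens. It suffices to show that $\RHom(\C_\Sigma,K)=0$.

On $Y\times\C$, let $\rho$, $m$ and $q$ send $(w,t,c)$ to $(w,t)$, $(w,t+c)$ and $c$, respectively. Consider
\[
H=Rq_*R\mathcal Hom(\rho^{-1}\C_\Sigma,m^!K).
\]
Its costalk at $c=0$ is $\RHom(\C_\Sigma,K)$, and $q$ is proper on the support.

Suppose that $\gamma\,dc\in\ms(H)$ with $\gamma\neq0$. By (S2), there are covectors $(\xi_i,\tau_i)\in\ms(K)$ and $(\xi_i',\tau_i')\in\ms(\C_\Sigma)$ with $\tau_i,\tau_i'\to\gamma$ and $\xi_i-\xi_i'\to0$. For large $i$ we have $|\xi_i|\le a|\tau_i|$ and $|\xi_i'|>(a+1)|\tau_i'|$, a contradiction. So $H$ is constant on $\C$. Since $Rm_!\rho^{-1}=\pi^{-1}R\pi_!$, we have
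\[
R\Gamma(\C,H)=\RHom(R\pi_!\C_\Sigma,R\pi_*K)=0 .
\]
Hence $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Let $\mathcal Z\subset Y$ be the image of $\Lambda$. It is a hypersurface, finite over $W$, and $K$ is locally constant on its connected complement. Each line $\ell=\pi^{-1}(w)$ is non-characteristic for $K$. Locally over $W$, the complex $K$ is locally constant for large $|t|$. So base change holds for $\pi$, and $R\Gamma(\ell,K|_\ell)=0$.

Join a point $b\in\ell\setminus\mathcal Z$ to the points of $\ell\cap\mathcal Z$ by paths meeting only at $b$. Computing $R\Gamma(\ell,K|_\ell)$ on the resulting tree gives
\begin{equation}\label{eq:tree}
K_b\cong\bigoplus_{s\in\ell\cap\mathcal Z}\mathrm{Cone}(K_s\to K_b).
\end{equation}
The $r$ local branches of $f$ are distinct, since their differentials are the sheets of $L$. So for general $w$ there are $r$ summands. Each is a microlocal stalk, up to shift. Thus the generic stalk of $K$ has total dimension $r$. Applying \eqref{eq:tree} to an arbitrary line now shows that all stalks are finite dimensional and lie in a fixed range of degrees.

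The set $\Lambda\cup0$ is a closed algebraic conic Lagrangian, so it lies in the union of the conormals of an algebraic $\mu$-stratification. By \cite[Proposition 8.4.1]{KS}, $K$ is constructible for that stratification. Microlocal stalks are exact on perverse sheaves, up to shift. So exactly one irreducible constituent of the perverse cohomology of $K$ has $\Lambda$ in its microsupport, and the multiplicity is one. Let $F$ correspond to it under the Riemann--Hilbert correspondence.
\end{proof}

\section{The Bimodule of a Symplectomorphism}

Let $V=\A^n$ and $W=V\times V$, with $w=(x,y)$. We identify $A$-bimodules with $\D_W$-modules by the transposition $\partial_y\mapsto-\partial_y$. For $\phi\in\mathrm{Symp}(T^*V)$, write $z=(y,\eta)$ and $\phi(z)=(x,\chi)$. The graph of $\phi$ is then the Lagrangian
\[
L_\phi=\{(x,y;\chi,-\eta):z\in T^*V\}.
\]
In this section we prove:

\begin{thm}\label{thm:kernel}
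For every $\phi$, there is an invertible bimodule $M_\phi\in\Quant(L_\phi)$.
\end{thm}

An invertible $A_k$-bimodule induces an automorphism of the center, and its $p$-support is the graph of that automorphism. It is a Morita equivalence between Azumaya algebras of equal rank. So it has multiplicity one, and tensoring with it moves $p$-supports by the automorphism and preserves multiplicities.

It follows that the $\phi$ satisfying the theorem form a group. This group contains $\mathrm{Sp}_{2n}(\C)$, which acts on $A$, because $(a+b)^p=a^p+b^p$ for linear elements of $A_k$ when $p>2$.

We may therefore assume that \emph{$L_\phi\to W$ is finite}, of degree $r$. To see this, let $H\subset\PP^{2n}$ be the hyperplane at infinity. Since $\phi$ is a homeomorphism, the boundary of its graph in $\PP^{2n}\times\PP^{2n}$ lies in $H\times H$. This boundary has dimension less than $2n$, while $\{x=y=0\}$ has codimension $2n$ in $H\times H$. The group $\mathrm{Sp}_{2n}\times\mathrm{Sp}_{2n}$ acts transitively on $H\times H$. So the two become disjoint after $\phi$ is composed with general linear maps on both sides. Then $L_\phi\to W$ is proper and affine, hence finite.

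Now $L_\phi$ is the image of a linear Lagrangian under $\phi\times\mathrm{id}$, so Theorem \ref{thm:regular} provides a module $F$. Let $F'$ be the image of its dual under $(x,y,t)\mapsto(y,x,-t)$. Off the zero section, their characteristic varieties are
\[
\Lambda=\{(x,y,-f(z);\tau\chi,-\tau\eta,\tau)\},\qquad
\Lambda'=\{(y,x,f(z);\tau\eta,-\tau\chi,\tau)\}.
\]
Thus $F'$ satisfies Theorem \ref{thm:regular} for $L_{\phi^{-1}}$, and the roles of $F$ and $F'$ are symmetric. We also write $\tau$ for $\partial_t$. Put $B=A[\tau^{\pm1}]$, and consider the $B$-bimodules
\[
E=F[\tau^{-1}],\qquad E'=F'[\tau^{-1}].
\]
They are nonzero, since a $\tau$-torsion module is pulled back from $W$.

\subsection{Convolution}

We need Tamarkin's estimate for non-proper direct images, in the form of \cite[Theorem 1.16]{GS}.

\begin{enumerate}
\item[(S4)] Let $u:W\times V_1\to W\times V_2$ be induced by a linear map of vector spaces, and let $G$ be a bounded complex. If $(w,b;\xi,\beta)\in\ms(Ru_*G)$, then there are $(w_i,a_i;\xi_i,\alpha_i)\in\ms(G)$ with $(w_i,u(a_i);\xi_i,\alpha_i)\to(w,b;\xi,u^*\beta)$.
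\end{enumerate}

\begin{prop}\label{prop:conv}
Both $E'\otimes^L_BE$ and $E\otimes^L_BE'$ are nonzero finite direct sums of shifts of $B$. Moreover, $E$ and $E'$ are finitely generated over $B$ on each side.
\end{prop}

\begin{proof}
The complex $P=F'\otimes^L_{A[\tau]}F$ is the Koszul complex of the operators $x'-x$, $\partial_{x'}+\partial_x$ and $\tau'-\tau$ on $F'\boxtimes F$. In other words, we restrict to $x'=x$, integrate over $x$, and push forward along $(t',t)\mapsto t'+t$. So $P$ is a regular holonomic complex on $Y$. The restriction is non-characteristic, because $\Lambda$ and $\Lambda'$ lie in $\Omega$.

By (S4), a point of $\Ch(P)\cap\Omega$ is a limit of points
\[
\bigl(y_i',\,y_i,\,f(z_i')-f(z_i);\ \tau_i'\eta_i',\,-\tau_i\eta_i,\,\tau\bigr)
\]
with $\tau_i,\tau_i'\to\tau$, $x_i'=x_i$ and $\tau_i\chi_i-\tau_i'\chi_i'\to0$. Since $\tau\neq0$, the sequences $z_i$ and $z_i'$ converge. Their limits have the same image under $\phi$, so they are equal. Hence $\Ch(P)\cap\Omega$ lies in the conormal bundle of $\Delta\times\{0\}$, where $\Delta\subset W$ is the diagonal.

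Consider an irreducible constituent of the cohomology of $P$. On $\{t\ne0\}$ its perverse sheaf is locally constant in $t$, with scalar monodromy by Schur's lemma. So the constituent is $P_1\boxtimes P_2$, where $P_2$ is $\mathcal O$, the delta module at $0$, or
\[
\mathcal K_\alpha=\D_{\A^1}/\D_{\A^1}(\tau t-\alpha),\qquad\alpha\notin\mathbb Z.
\]
In the first case, $P_2[\tau^{-1}]=0$. In the other cases, $P_2[\tau^{-1}]$ is free of rank one over $\C[\tau^{\pm1}]$, and our estimate gives $\Ch(P_1)\subset T^*_\Delta W$. Then $P_1$ comes from an irreducible regular connection on $\Delta\cong\A^n$, so it is the bimodule $A$.

Thus the cohomology of $P[\tau^{-1}]=E'\otimes_B^LE$ consists of iterated extensions of $B$. Over $\D(W)[\tau^{\pm1}]$ we have $\Ext^i(B,B)=H^i_{dR}(V)[\tau^{\pm1}]=0$ for $i>0$. So $P[\tau^{-1}]$ is a finite sum of shifts of $B$.

To see that it is nonzero, write it as $F'\otimes^L_{A[\tau]}E$, and form the further Koszul complex of $y'-y$, $\partial_{y'}+\partial_y$ and $t'+t$. By the definition of $F'$, the result is $\RHom_{\D_Y}(F,E)$ up to shift. This contains the nonzero localization map. The other tensor product is handled by symmetry.

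Finally, a shift of $B$ is a retract of $E'\otimes^L_BE$ as a complex of left modules. The inclusion is given by one cohomology class, so it factors through $E'\otimes^L_BN$ for some finitely generated left submodule $N\subset E$. Apply $E\otimes^L_B-$. A shift of $E$ becomes a retract of $E\otimes^L_BE'\otimes^L_BN$, which is a finite sum of shifts of $N$. So $E$ is finitely generated on the left. The other three cases are the same.
\end{proof}

\subsection{Calculation of the $p$-support}

We choose $R$ so that the finite generation, and the isomorphisms
\begin{equation}\label{eq:tensor}
E'\otimes_BE\cong B^{m},\qquad E\otimes_BE'\cong B^{m'}\qquad(m,m'\ge0),
\end{equation}
hold over $R$. In the next three lemmas all varieties over $k$ are Frobenius twisted, and we use $(w,t;\xi,\tau)$ for the coordinates on $T^*Y_k^{(1)}$.

Let $S$ be the part of the $p$-support of $F_k$ where $\tau\ne0$. It is nonempty by (P2). By (P1), its components are Lagrangian, of dimension $2n+1$ and of degree at most some fixed $e<p$. Forgetting $t$ maps $S$ onto the support $\Gamma$ of the bimodule $E_k$. We regard $\Gamma$ as a correspondence from $T^*V\times\Gm$ to itself. Fix a component $S_1$ of $S$.

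\begin{lem}\label{lem:graph}
Both projections $\Gamma\to T^*V\times\Gm$ are isomorphisms. The map $S_1\to\Gamma$ is finite and surjective, of degree at most $e$, and $S_1\to W\times\Gm$ is dominant.
\end{lem}

\begin{proof}
By Proposition \ref{prop:conv}, both projections from $S$, and from $\Gamma$, to $T^*V\times\Gm$ are finite. They are surjective by dimension. The same holds for the support $\Gamma'$ of $E_k'$.

A tensor product of nonzero modules over a matrix algebra is nonzero. So \eqref{eq:tensor} shows that $\Gamma'\circ\Gamma$ and $\Gamma\circ\Gamma'$ lie in the diagonal. If $(a,b)$ and $(a,b')$ lie in $\Gamma$, choose $(c,a)\in\Gamma'$; then $b=c=b'$. By symmetry both projections of $\Gamma$ are bijective. In particular $\Gamma$ is irreducible, and $S_1$ maps onto it.

The projections from $S_1$ are linear, so they have degree at most $e<p$. The projections of $\Gamma$ are therefore separable, hence birational. They are isomorphisms because the target is normal.

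Lastly, suppose a nonzero polynomial $h(w,\tau)$ vanishes on $\Gamma$. Applying (P2) to $\tau h$ shows that its leading coefficient in $\tau$ vanishes on $\Lambda$. This is impossible, as $\Lambda$ maps onto $W$.
\end{proof}

Call a rational one-form \emph{logarithmic} at a divisorial valuation ring $\mathcal O$ if it lies in the $\mathcal O$-span of the forms $du/u$, where $u$ runs over the nonzero rational functions.

\begin{lem}\label{lem:log}
For all $k$, the form $\lambda=\xi\,dw+\tau\,dt$ on $S_1$ is logarithmic at every divisorial valuation.
\end{lem}

\begin{proof}
Suppose first that $S_1$ dominates $Y$. On a dense open set $U\subset Y$, the module $F$ is a regular connection. It extends to a logarithmic connection on a normal crossings compactification $\overline U$ \cite{De}, and we spread this out over $R$. Logarithmic vector fields are closed under $p$-th powers, so their $p$-curvatures preserve the extended bundle. The pairing of $\lambda$ with such a field is an eigenvalue of its $p$-curvature. It is therefore locally integral over $\mathcal O_{\overline U}$.

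A valuation of $k(S_1)$ has a center on $\overline U$. In adapted coordinates there, $\lambda=\sum a_i\,du_i/u_i$ with the $a_i$ integral. The $a_i$ lie in the valuation ring, as required.

We reduce the general case to this one by a twist. Choose $\alpha\in\C$ transcendental over $R$. The convolution $F_\alpha=F\otimes_{\C[\tau]}\mathcal K_\alpha$ is regular holonomic. It is the module $E$, with $t$ acting as $t+\alpha\tau^{-1}$. Jacobson's formula gives the identity of operators
\[
(t+\alpha\tau^{-1})^p=t^p+(\alpha^p-\alpha)\tau^{-p}.
\]
So the twist translates $S_1$ by $t\mapsto t+c/\tau$, where $c=\alpha^p-\alpha$. This changes $\lambda$ by the logarithmic form $-c\,d\tau/\tau$. By Lemma \ref{lem:graph}, $\tau$ is transcendental over $k(w)$ on $S_1$. Hence the translate dominates $Y$ for all but at most one $c$.

The first paragraph applies to $F_\alpha$ over some finitely generated ring $R'\supset R[\alpha]$. By Chevalley's theorem, the image of $\Spec R'$ in $\Spec R[\alpha]$ contains $\{h\ne0\}$ for some nonzero polynomial $h(\alpha)$. Invert a nonzero coefficient of $h$ in $R$. Then each $R\to k$ extends to $R'$, and $\alpha$ may take any value outside a finite set. We choose a value for which the translate is dominant.
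\end{proof}

\begin{lem}\label{lem:support}
For all $k$, we have $\Gamma=\{(w,\tau\zeta,\tau):(w,\zeta)\in L_{\phi,k}^{(1)},\ \tau\neq0\}$.
\end{lem}

\begin{proof}
Let $\bar t$ be the trace of $t$ along $S_1\to\Gamma$, divided by the degree. It is regular on $\Gamma\cong\A^{2n}\times\Gm$. The normalized trace of $\lambda$ is $\bar\lambda=\xi\,dw+\tau\,d\bar t$. This form is closed, because $S_1$ is Lagrangian.

A cover of degree less than $p$ is tamely ramified, so its logarithmic forms are spanned by pullbacks of logarithmic forms. By Lemma \ref{lem:log}, $\bar\lambda$ thus has at most a logarithmic pole along the boundary of $\Gamma$ in $\PP^{2n}\times\Gm$. But $H^0(\PP^{2n},\Omega^1(\log H))=0$. So $\bar\lambda=u\,d\tau$ for a function $u$, and $du\wedge d\tau=0$. Put $\zeta=\xi/\tau$. Differentiating $\zeta\,dw+d\bar t=u\,d\tau/\tau$ gives
\begin{equation}\label{eq:iso}
d\zeta\wedge dw=0\quad\text{on }\Gamma .
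\end{equation}

In the coordinates $(w,\zeta)$, the fibre of $\Gamma$ over $\tau$ is the graph of an automorphism $\psi_\tau$ of $T^*V$. Contracting \eqref{eq:iso} with $\partial/\partial\tau$ shows that $\partial\psi_\tau/\partial\tau$ is symplectically orthogonal to the image of $d\psi_\tau$. So it is zero.

The graph of each coordinate function of $\Gamma$ over $T^*V\times\Gm$ is a linear projection of $S_1$, so it has degree at most $e$. Hence the powers of $\tau$ occurring in $\psi_\tau$ lie between $-e$ and $e$. Since $e<p$, the map $\psi_\tau=\psi$ does not depend on $\tau$.

Suppose $h(w,\zeta)$ vanishes on $L_\psi$. For large $j$, the polynomial $\tau^jh(w,\xi/\tau)$ is homogeneous in $(\xi,\tau)$ and vanishes on the whole $p$-support of $F_k$. By (P2) it vanishes on $\Lambda$. Therefore $L^{(1)}_{\phi,k}\subset L_\psi$, and the two graphs coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
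Set $M=E/(\tau-1)E=F/(\tau-1)F$, and define $M'$ in the same way from $F'$. These are holonomic $\D_W$-modules. By Lemma \ref{lem:support}, $M_k$ is supported in $L_{\phi,k}^{(1)}$.

The restriction of $F$ to a general line $\pi^{-1}(w)$ is regular holonomic, and its characteristic cycle contains $r$ cotangent fibres, each once. The operator $\partial_t-1$ is injective on it, since $e^t$ is irregular. By Deligne's index formula \cite[II.6]{De}, the cokernel has dimension $r$. So $M$ has generic rank $r$ over $W$.

Thus $M_k$ has rank $rp^{2n}$ over $W_k^{(1)}$, and so generic length $p^{2n}$ on $L_{\phi,k}^{(1)}$. This says that $M\in\Quant(L_\phi)$. It also says that $M_k$ has rank one over the domain $A_k$ on each side. The same holds for $M_k'$. Setting $\tau=1$ in \eqref{eq:tensor} gives $M'\otimes_AM\cong A^m$ and $M\otimes_AM'\cong A^{m'}$. Comparing ranks over the generic point of the center of $A_k$ gives $m=m'=1$. So $M$ is invertible.
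\end{proof}

\section{Quantizations of $L$}

The bimodule $M_\phi$ reduces all three assertions to the case of a conormal bundle.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (P2), every member of $\Quant(\tilde L)$ is supported on $X$. So Kashiwara's equivalence and (P3) identify $\Quant(L)$ with $\Quant(\tilde L)$. The equivalence $M_\phi\otimes_A-$ preserves holonomicity and multiplicities, and moves $p$-supports by $\phi^{(1)}$. It therefore identifies $\Quant(T^*_Z\A^n)$ with $\Quant(\tilde L)$. Both identifications preserve $\Ext^1$.

Since $\tilde L$ is an affine space bundle over both $L$ and $Z$, we have $\pi_1(L)\cong\pi_1(Z)$ and $H^1_{dR}(Z)=0$. It remains to treat $T^*_Z\A^n$.

Let $N\in\Quant(T^*_Z\A^n)$. By (P2), $\Ch(N)\subset T^*_Z\A^n$, so $N$ is the direct image of a vector bundle $\mathcal V$ with flat connection on $Z$. By (P3), $\mathcal V$ has rank one, and its $p$-curvature vanishes for all $k$. Katz's theorem \cite[Theorem 13.0]{Ka}, applied on curves, says that such a connection has regular singularities. So $\mathcal V$ is determined by its monodromy, which is a character of the finite group $H_1(Z,\mathbb Z)$.

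Conversely, the regular connection attached to such a character becomes trivial on a finite \'etale cover. Its $p$-curvature therefore vanishes for all $k$. So $\Quant(T^*_Z\A^n)$ is nonempty, its members are irreducible, and the characters act on it simply transitively by tensor product. Finally, $\Ext^1(N,N)=H^1_{dR}(Z)=0$.
\end{proof}

\section{Autoequivalences of the Weyl Algebra}

We finish with Theorem \ref{thm:weyl}. The passage from a bimodule to a symplectomorphism follows the idea of \cite{BK} and \cite{Ts}. We first recognize the identity.

\begin{lem}\label{lem:id}
Let $N$ be a holonomic invertible bimodule. Suppose that, however large $R$ is taken, there is some $R\to k$ for which $N_k$ is supported on the diagonal. Then $N\cong A$.
\end{lem}

\begin{proof}
If $\Ch(N)$ were not contained in $T^*_\Delta W$, the same would be true for all $k$, contradicting (P2). So $N$ is the direct image of a connection on $\Delta\cong\A^n$. It has rank one by (P3), so it is $\mathcal Oe^h$ for a polynomial $h$. The $p$-support of this connection is the twisted graph of $dh$. If $dh\ne0$, inverting one of its coefficients in $R$ gives a contradiction.
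\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
By the lemma, $M_\phi$ is unique and $M_\phi\otimes_AM_\psi\cong M_{\phi\psi}$. The resulting homomorphism is injective, since the $p$-supports determine $\phi$.

Let $N$ be an invertible bimodule. It is finitely generated on the left, and the generators of $A$ act on the right with bounded degree for a good Bernstein filtration. So $N$ has Gelfand--Kirillov dimension $2n$ over $\D(W)$, which means that it is holonomic. By (P1), for all $k$ its $p$-support is the twisted graph of a symplectomorphism $\phi_k$, and $\phi_k^{\pm1}$ have degree at most some fixed $e$.

Symplectomorphisms with this bound form an affine $R$-scheme of finite type. The closure of the points $\phi_k$ has an irreducible component $\Spec R'$ which dominates $\Spec R$. Embed $R'$ in $\C$ over $R$, and let $\phi$ be the corresponding complex symplectomorphism. The points $\phi_k$ lying on $\Spec R'$ are dense in it. So by Chevalley's theorem, for any finitely generated ring between $R'$ and $\C$, one of them lifts to that ring. At such a point, $M_\phi^{-1}\otimes_AN$ is supported on the diagonal. Lemma \ref{lem:id} gives $N\cong M_\phi$.
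\end{proof}

\end{document}
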